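# Foliations by caustics of analytic arcs: optimal regularity and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glutsyuk proved that every open strictly convex smooth arc has infinitely many $C^\infty$ foliations by caustics. We determine how regular these foliations can be when the arc is analytic. There is always an infinite-dimensional family of them that are real-analytic off the arc and of Gevrey class $3$ up to it. The exponent $3$ is optimal. If an algebraic arc has a foliation by caustics of Gevrey class $s<3$ near a single point, then it is a conic. Thus, for algebraic arcs, the Birkhoff conjecture without closedness of the caustics is true below Gevrey class $3$ and false from class $3$ on.

## 1. Introduction

An *arc* is a real-analytic immersion $\gamma:J\to\mathbb R^2$ of an open interval, with positive curvature $\kappa$. It may be unbounded, intersect itself, or be the universal cover of an oval. We parametrize it by the angle $\varphi$ of its outer normal $\mathbf n(\varphi)$.

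A *collar* is a set $\{\varphi\in J,\ 0\le y<\varepsilon(\varphi)\}$, with $\varepsilon$ continuous and positive, immersed in the plane by $\gamma(\varphi)-y\,\mathbf n(\varphi)$. Consider a $C^\infty$ foliation of a thin collar that has $\gamma$ as a leaf. The tangent lines of the other leaves cut short chords from $\gamma$. It is a *foliation by caustics* if any two distinct such chords that are tangent to the same leaf and share an endpoint obey the reflection law there. For immersed arcs these are the lifted caustics of [G1].

The foliation is of *class $G^s$* ($s\ge1$) at a point of $\gamma$ if the angle $\vartheta$ of its tangent line field satisfies
$$|\partial^\alpha\vartheta|\le C^{|\alpha|+1}\alpha!^{\,s}$$
near that point, up to the boundary. Class $G^1$ means analytic up to the boundary.

### Previous results

**Existence.** Melrose [M] constructed germs of $C^\infty$ foliations by caustics. Glutsyuk [G1], using the formal integral of Marvizi and Melrose [MM], constructed an infinite-dimensional family of $C^\infty$ foliations along the whole arc. His construction uses cut-off functions and gives only $C^\infty$ regularity, even for analytic arcs.

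In the analytic category, Voronin [V] obtained local sectorial normal forms for the relevant class of maps. Gramchev and Popov [GP] obtained Gevrey normal forms with exponentially small errors. Oshima [O] showed that the normal form of general analytic glancing hypersurfaces can diverge.

**Rigidity.** Bialy and Mironov [BM1] and Glutsyuk [G2] proved that an arc with a nontrivial first integral *polynomial in the velocity* is a conic. For *closed* caustics, following [KS] and [BM2], a recent preprint [OAI] proves that an oval with a collar of closed caustics is an ellipse. None of these rigidity theorems is used below.

### New results

**Theorem A.** *Every arc has a collar $U$ carrying a family $\mathcal F_c$, $c\in[0,1]^{\mathbb N}$, of foliations by caustics with the following properties.*

1. *Each $\mathcal F_c$ is real-analytic in $U\setminus\gamma$ and of class $G^3$ at every point of $\gamma$.*
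2. *At every point of $\gamma$ their germs are pairwise distinct.*
3. *They depend smoothly on any finite number of the parameters.*

**Theorem B.** *Suppose $\gamma$ lies on an algebraic curve. If some subarc has a foliation by caustics of class $G^s$ with $s<3$, then $\gamma$ lies on a conic.*

Conics do have analytic foliations by caustics, namely by confocal conics. So Theorems A and B give the optimal Gevrey class for every algebraic arc: it is $1$ for conics and $3$ otherwise.

The obstruction also applies to transcendental arcs. A *continuation* of $\gamma$ is a holomorphic map $X:\mathcal C\to\mathbb{CP}^2$ from a connected Riemann surface which, on some disc, is the complexification of a germ of $\gamma$.

**Theorem C.** *Suppose some continuation of $\gamma$ has an inflection point or a singular branch at a point of $\mathbb C^2$. Then no subarc of $\gamma$ has a foliation by caustics of class $G^s$ with $s<3$.*

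This covers, for instance, convex pieces of the graph of any entire function whose second derivative has a complex zero.

**Corollary D.**

(i) *If the billiard in an algebraic arc has a nonconstant meromorphic first integral, defined on the space of lines near one tangent line, then the arc lies on a conic.*

(ii) *Let $\mathcal E$ be the Banach space of functions holomorphic in the unit disc, continuous on its closure and real on the real axis. Among the $f\in\mathcal E$ with $f''>0$ on $[-\frac12,\frac12]$, the conclusion of Theorem C holds for the graph over $(-\frac12,\frac12)$ for all $f$ outside a meagre set.*

A polynomial integral forces the arc to be algebraic (Bolotin; see [BM1]). So (i) extends the planar theorem quoted from [BM1, G2] from polynomial integrals to arbitrary meromorphic germs. We do not settle whether Theorem B holds for every transcendental arc.

### Sources of the methods

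Section 3 reproves a version of Voronin's sectorial normalization, using a difference operator in the spirit of [FS]. It combines this with the interpolating vector fields of Gelfreich and Vieiro [GV]. The plan of studying complex branches and finishing with a Plücker formula comes from [BM1, G2]. Lemma 6 is a known fact of Écalle–Voronin theory.

The idea of controlling monodromy by recovering the middle of a reflected chain from its ends appears in [OAI], and for difference fields in [CH]. Lemma 7 implements it by a short argument with distances in a graph.

## 2. The formal foliation

### 2.1. The complex billiard map

Let $X:\mathcal C\to\mathbb{CP}^2$ be a continuation, and extend the Euclidean metric bilinearly to $\mathbb C^2$. Call a point *ordinary* if $X$ is finite and immersive there, with non-isotropic tangent and nonzero curvature. The set $\mathcal C^\circ$ of ordinary points has discrete complement, so it is connected.

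Let $\zeta$ be a local coordinate on $\mathcal C^\circ$. The angle between the tangent at $\zeta$ and the chord to $\zeta+\delta$ is holomorphic, with a simple zero on $\delta=0$. Hence the billiard map $F:(P_0,P_1)\mapsto(P_1,P_2)$ is holomorphic near the diagonal of $\mathcal C^\circ\times\mathcal C^\circ$.

Call coordinates $(\zeta,\delta)$ on this surface *adapted* if the diagonal is $\{\delta=0\}$. In any adapted coordinates,
$$F(\zeta,\delta)=\bigl(\zeta+a(\zeta)\delta+O(\delta^2),\ \delta+O(\delta^2)\bigr),\qquad a\ne0. \tag{1}$$
The swap $\beta(P_0,P_1)=(P_1,P_0)$ conjugates $F$ to $F^{-1}$.

By (1), $F^*-1$ raises the order of vanishing in $\delta$. Therefore
$$V=\log F^*=\lim_{N\to\infty}V_N,\qquad V_N=\sum_{j=1}^N\frac{(-1)^{j-1}}{j}(F^*-1)^j,$$
is a derivation of formal power series in $\delta$. This formal vector field is independent of coordinates and $F$-invariant, and $\beta_*V=-V$. Its slope
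$$\hat S=\frac{V\delta}{V\zeta}=\sum_{j\ge1}S_j(\zeta)\delta^j$$
defines the *formal foliation*. If $H$ is an $F$-invariant formal series, with holomorphic or merely smooth coefficients, then $VH=0$. That is,
$$H_\zeta+\hat S\,H_\delta=0. \tag{2}$$

### 2.2. Growth of coefficients

A series $\sum g_j(\zeta)\delta^j$ with holomorphic coefficients has *order $\le\theta$* near a point if $|g_j|\le C^{j+1}j!^{\,\theta}$ near that point. By Cauchy's inequalities, this holds exactly when, for each $N$, the series agrees modulo $\delta^{N+1}$ with a holomorphic function bounded by $C^{N+1}$ on $|\delta|\le cN^{-\theta}$. So the notion does not depend on the adapted coordinates.

We use the standard fact that such series are closed under products, inversion of units, exponentials, differentiation, integration and division by $\delta$. In particular, the order of $\hat S$ is independent of coordinates.

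By (1), the first $N$ iterates of $F$ stay in a fixed chart when $|\delta|\le c/N$. Hence, for holomorphic $g$,
$$|V_Ng|\le C\,2^N\quad\text{for }|\delta|\le c/N,\qquad V_Ng\equiv Vg \pmod{\delta^{N+1}}. \tag{3}$$
Thus $Vg$ and $\hat S$ always have order $\le1$.

Call a series *subcritical* if it has order $\le\theta$ for some $\theta<1$. Call $X$ subcritical if $\hat S$ is subcritical near every ordinary point.

**Lemma 1.** *Suppose $|S_j|\le C^{j+1}j!^{\,\theta}$, with $\theta<1$, on a segment $E$ in one adapted chart. Then $X$ is subcritical.*

*Proof.* Let $D\supset E$ be a relatively compact domain in the chart, and let $K\subset D$ be compact. The two-constants theorem gives $\lambda>0$ such that
$$\|S_j\|_K\le\|S_j\|_E^\lambda\,\|S_j\|_D^{1-\lambda}.$$
So $\hat S$ has order $\le\lambda\theta+1-\lambda<1$ on $K$. Continue along chains of charts in the connected surface $\mathcal C^\circ$. ∎

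### 2.3. Lines and caustics

For the real arc put $\mathbf e=\mathbf n'$, $h=\gamma\cdot\mathbf n$ and $\rho=1/\kappa$. Give the line $\{x\cdot\mathbf n(\varphi)=h(\varphi)-y\}$ the coordinates $(\varphi,y)$. It passes through $\gamma(\psi)$ when
$$y=\int_\varphi^\psi\rho(\alpha)\sin(\alpha-\varphi)\,d\alpha=\tfrac12\rho(\varphi)(\psi-\varphi)^2+\cdots.$$
The right side has an analytic square root. So, with $y=\eta^2$, the pair $(\varphi,\eta)$ is an adapted coordinate system, and $\beta(\varphi,\eta)=(\varphi,-\eta)$.

Consider a foliation $dy/d\varphi=\sigma(\varphi,y)$ of the lines with $y\ge0$, where $\sigma(\varphi,0)=0$. Put
$$\Psi(\varphi,y)=\gamma(\varphi)-y\,\mathbf n(\varphi)-\sigma(\varphi,y)\,\mathbf e(\varphi). \tag{4}$$
This is a local diffeomorphism along $y=0$. Along a leaf $y(\varphi)$ we have $d\Psi/d\varphi=(\rho-y-y'')\,\mathbf e$. So, near $y=0$, the map $\Psi$ sends each leaf to its envelope, which is strictly convex.

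Conversely, take a foliation of a collar with $\gamma$ as a leaf. Sending a point to the tangent line of its leaf is a local diffeomorphism along $\gamma$, and its inverse has the form (4). The class $G^s$ is stable under composition and inversion [K]. Hence **the planar foliation is $G^s$ if and only if $\sigma$ is $G^s$.**

**Lemma 2.** *If a subarc of $\gamma$ has a foliation by caustics of class $G^s$ with $s<3$, then every continuation of $\gamma$ is subcritical.*

*Proof.* Locally, the corresponding foliation of lines is given by a smooth function $H(\varphi,y)$ with $H_y\ne0$. The caustic property says that $H\circ F=H$. By (2), in the coordinates $(\varphi,\eta)$, the series $\hat S$ is the Taylor series of $\sigma(\varphi,\eta^2)/(2\eta)$.

On a real segment, its coefficient of $\eta^{2j-1}$ is therefore bounded by
$$C^{j+1}j!^{\,s-1}\le C^{j+1}(2j)!^{\,(s-1)/2}.$$
The other coefficients vanish, and $(s-1)/2<1$. Apply Lemma 1, first to a complex neighbourhood of $J$ and then to the continuation. ∎

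## 3. Proof of Theorem A

In Lazutkin's analytic adapted coordinates [L],
$$F(T,Z)=\bigl(T+Z+Z^3f_1(T,Z),\ Z+Z^4f_2(T,Z)\bigr).$$
Here $T=\int\kappa^{2/3}d\ell$ parametrizes the initial point of the chord, and $\ell$ is arc length. We assume that the range $J_L$ of $T$ contains $0$.

A *wedge* at a real point $t_0$ is a complex domain
$$\{|t-t_0|<\epsilon,\quad 0<|z|<\epsilon,\quad |\arg z|<\epsilon\}.$$
Up to shrinking $\epsilon$, this notion is unchanged by real adapted coordinate changes that preserve the positive side.

### Step 1. A difference equation

Let $D=\{|\operatorname{Re}t|+|\operatorname{Im}t|<a\}$, with $a$ so small that $f_1,f_2$ are holomorphic near $\bar D\times\{0\}$. Let $\mathcal H$ be the Banach algebra of functions holomorphic in $D$ and $\frac12$-Hölder on $\bar D$.

**Lemma 3.** *For $0<|z|\le1$ and $|\arg z|\le\pi/8$ there are linear operators $R_z:\mathcal H\to\mathcal H$ with $\|R_z\|\le C/|z|$ and*
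$$(R_zg)(t+z)-(R_zg)(t)=g(t)\qquad(t,\,t+z\in D).$$
*They preserve joint holomorphy in $(t,z)$ and symmetry under complex conjugation.*

*Proof.* Let $l(t)=l_0+l_1t$ agree with $g$ at $\pm ia$. Let $\Gamma_-$ and $\Gamma_+$ be the left and right halves of $\partial D$. Put
$$g_\pm(t)=\frac{e^{-t^2}}{2\pi i}\int_{\Gamma_\mp}\frac{e^{\tau^2}(g-l)(\tau)}{\tau-t}\,d\tau .$$
Then $g=l+g_++g_-$ in $D$.

Each density, extended by zero, is $\frac12$-Hölder on $\partial D$. By the Plemelj–Privalov theorem, its Cauchy integral is bounded and $\frac12$-Hölder on each side of $\partial D$, with norm at most $C\|g\|$. It is also holomorphic off $\Gamma_\mp$. So $e^{t^2}g_\pm$ is holomorphic, with such a bound, on the convex quadrant $|\arg(a\pm t)|<\pi/4$. This quadrant contains $D$ and is invariant under $t\mapsto t\pm z$.

Define
$$R_zg=\frac{l_0t}{z}+\frac{l_1t(t-z)}{2z}+\sum_{n\ge1}g_-(t-nz)-\sum_{n\ge0}g_+(t+nz).$$
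The $n$-th terms have norm at most $Ce^{-n^2|z|^2/2}\|g\|$, which gives the norm bound. The equation follows by telescoping. The last assertion is clear from the formula. ∎

### Step 2. Exact coordinates along the whole arc

We seek $\Phi(t,z)=(t+z^2\alpha_1,\ z+z^3\alpha_2)$ such that
$$\Phi(t+z,z)=F(\Phi(t,z)). \tag{5}$$
It suffices to find a fixed point of the map $(\alpha_1,\alpha_2)\mapsto(\tilde\alpha_1,\tilde\alpha_2)$ given by
$$\tilde\alpha_2=zR_z\bigl[(1+z^2\alpha_2)^4f_2\circ\Phi\bigr],\qquad
\tilde\alpha_1=zR_z\bigl[\tilde\alpha_2+(1+z^2\alpha_2)^3f_1\circ\Phi\bigr].$$
Its value at $0$ is bounded uniformly in $z$. On any fixed ball of $\mathcal H^2$ its Lipschitz constant is $O(|z|^2)$. So for small $z$ Picard iteration converges to a uniformly bounded fixed point. It is holomorphic in $(t,z)$ and real for real arguments.

Now let $t_0\in J_L$. For $(t,z)$ in a small wedge at $t_0$, there is an integer $n=O(1/|z|)$ with $t-nz\in D$. Put
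$$\Phi(t,z)=F^n\Phi(t-nz,z).$$
Suppose the intermediate iterates $(T_j,Z_j)$ have so far satisfied $|Z_j|\le2|z|$, with $T_j$ near $\bar D\cup[0,t_0]$. Summing the errors in Lazutkin's formula gives
$$Z_j=z+O(z^3),\qquad T_j=t-(n-j)z+O(z^2).$$
By induction these conditions hold up to $j=n$. The value does not depend on $n$, by (5) and the convexity of $D$.

Thus $\Phi$ is holomorphic on a wedge at every point of $J_L$, satisfies (5), and equals $(t+O(z^2),\,z+O(z^3))$. By Cauchy's inequalities, $D\Phi=\mathrm{Id}+O(z)$ on smaller wedges. So $\Phi$ has a holomorphic inverse on a wedge at each point. On the real domain it extends as a $C^1$ map equal to the identity on $z=0$, and is therefore injective on a thin collar.

We have obtained coordinates $(t,z)$ along the whole arc, holomorphic on wedges, in which $F(t,z)=(t+z,z)$.

### Step 3. Gevrey estimates

Put $V^0=z\,\partial_t$, and let $g$ be either $\varphi$ or $y$. For $(t,z)$ in a small wedge, the function $G(x)=g(t+xz,z)$ is holomorphic and uniformly bounded for $|x|\le c/|z|$.

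We have $V^0g=G'(0)$. By Newton's formula, $V_Ng$ is the derivative at $0$ of the polynomial interpolating $G$ at $0,1,\dots,N$. For $N|z|\le c/2$, Hermite's remainder formula gives
$$|V^0g-V_Ng|=\left|\frac{N!}{2\pi}\oint_{|x|=c/|z|}\frac{G(x)\,dx}{x^2(x-1)\cdots(x-N)}\right|\le C^{N+1}N!\,|z|^{N+1}.$$
Write $Vg=\sum g_j(\varphi)\eta^j$, and note that $|z|\asymp|\eta|$. Together with (3), this yields
$$\Bigl|V^0g-\sum_{j\le N}g_j\eta^j\Bigr|\le C^{N+1}N!\,|\eta|^{N+1} \tag{6}$$
when $N|\eta|$ is below a fixed constant. For larger $N|\eta|$, (6) holds after increasing $C$, because $V^0g$ is bounded and $|g_j|\le C^{j+1}j!$.

Since $\beta_*V=-V$ and $g\circ\beta=g$, only odd $j$ occur. So $V^0g/\eta$ is holomorphic on a wedge in $(\varphi,y)$, and for every $M$ it differs from a polynomial in $y$ of degree less than $M$ by at most $C^{M+1}(2M)!\,|y|^M$.

Apply Cauchy's inequalities on a fixed disc in $\varphi$ and a disc of radius $\epsilon y$ in $y$. For real $\varphi$ and $y>0$ this gives
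$$\bigl|\partial_\varphi^i\partial_y^M(V^0g/\eta)\bigr|\le C^{i+M+1}\,i!\,M!\,(2M)! . \tag{7}$$
Hence $V^0g/\eta$ is $G^3$ up to $y=0$. By (1), on $y=0$ we have $V^0\varphi/\eta\neq0$ and $V^0y/\eta=0$.

### Step 4. The family

The functions
$$\chi=e^{-1/z}\sin\frac{2\pi t}{z},\qquad H_c=z+\sum_{j\ge1}c_j\chi^j$$
are $F$-invariant. On a small wedge at any point, $|\chi|\le e^{-1/(2|z|)}$. The vector field
$$V^c=z\Bigl(\partial_t-\frac{\partial_tH_c}{\partial_zH_c}\,\partial_z\Bigr)$$
is tangent to the level curves of $H_c$. On smaller wedges it differs from $V^0$ by $O(e^{-b/|\eta|})$ for some $b>0$, uniformly in $c$. Since $e^{-b/|\eta|}\le N!\,(|\eta|/b)^N$, estimates (6) and (7) hold for $V^c$ too.

Thus $\sigma_c=V^cy/V^c\varphi$ is analytic for $y>0$, is $G^3$ up to $y=0$, and vanishes there. Derivatives of $H_c$ in the parameters are also exponentially small, so $\sigma_c$ is smooth in any finite number of them.

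The maps $\Psi_c$ given by (4) have the same $1$-jet along $y=0$, and their $C^2$ norms are locally bounded uniformly in $c$. So they are diffeomorphisms on a common collar, and their images contain a common collar $U$. Let $\mathcal F_c$ be the resulting foliations of $U$. They have the stated regularity by §2.3.

They are foliations by caustics. Indeed, in a thin collar $\partial H_c/\partial Z>0$, so $H_c$ is injective on the short chords starting at a given point. By invariance it is also injective on those ending there. If two distinct chords with a common endpoint have the same value of $H_c$, one is therefore the image of the other under $F$.

Finally, suppose $\mathcal F_c=\mathcal F_{c'}$ near a point of $\gamma$. Every local leaf close enough to the boundary meets $\{\chi=0\}$, where $H_c=H_{c'}$. Hence $H_c=H_{c'}$ near that point, and $c=c'$. ∎

## 4. The billiard map at a singular point

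Let $P$ be any point of a continuation, with local coordinate $\zeta$. The tangent direction has a limit at $P$. We choose affine coordinates $(u,v)$ as follows.

* **Type N** (non-isotropic limit): $(u,v)$ are complex orthonormal coordinates.
* **Type I** (isotropic limit): $u,v$ are $x_1\pm ix_2$, in some order.

In both cases we arrange that $m=dv/du$ vanishes at $P$. After a translation, the orders $p,q$ of $u,v$ at $P$ are nonzero integers, and $p<q$.

Lazutkin's element $\kappa^{2/3}d\ell$ defines a meromorphic sextic differential on $\mathcal C$:
$$\Theta=\kappa^4d\ell^6=\frac{(x_1'x_2''-x_2'x_1'')^4}{(x_1'^2+x_2'^2)^3}\,d\zeta^6 .$$
Its order at $P$ is $6(k-1)$, where
$$k=k_P=\frac{2q-p}{3}\quad\text{(type N)},\qquad k=k_P=\frac{p+q}{6}\quad\text{(type I)}.$$

**Proposition 4.** *Let $X$ be subcritical and $k_P>0$. Then:*

(a) *$q/p=2$, or the type is N and $q/p=-1$;*

(b) *the image of the germ of $X$ at $P$ is a smooth branch without inflection in $\mathbb{CP}^2$.*

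We prove (a) in Section 5 and (b) in Section 6. Both proofs start by extending $F$ to $P$ in blown-up coordinates.

Describe a pair of points by their parameters $\zeta$ and $r\zeta$. The ratio of the slope of their chord to the slope of the tangent at $\zeta$ is
$$\mathcal A(\zeta,r)=\frac{v(r\zeta)-v(\zeta)}{u(r\zeta)-u(\zeta)}\cdot\frac{u'(\zeta)}{v'(\zeta)} .$$
It is holomorphic near $(0,1)$, with $\mathcal A(\zeta,1)=1$ and
$$A(r):=\mathcal A(0,r)=\frac{p\,(r^q-1)}{q\,(r^p-1)}=1+\frac{q-p}2(r-1)+\cdots.$$
For two chords at the same point, with ratios $\mathcal A_\pm$, the reflection law is
$$\frac{\arctan(m\mathcal A_+)+\arctan(m\mathcal A_-)}{m}=\frac{2\arctan m}{m}\quad\text{(N)},\qquad \mathcal A_+\mathcal A_-=1\quad\text{(I)}. \tag{8}$$
Both equations are holomorphic at $m=0$. By the implicit function theorem, $F$ extends holomorphically to a neighbourhood of $(0,1)$:
$$F(\zeta,r)=(r\zeta,\ f(\zeta,r)),\qquad f(\zeta,r)=r+O((r-1)^2).$$
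The *model germ* $f(r)=f(0,r)$ satisfies
$$A(f(r))=\iota\bigl(A(1/r)\bigr), \tag{9}$$
where $\iota(A)=2-A$ in type N and $\iota(A)=1/A$ in type I.

We have $V\zeta=\zeta\cdot((r-1)+\cdots)$. So the logarithmic slope
$$\Sigma(\zeta,r)=\zeta\,\frac{Vr}{V\zeta}$$
is a power series in $r-1$ whose coefficients are holomorphic on a fixed disc around $\zeta=0$.

If $X$ is subcritical, then $\Sigma$ has some order $\theta<1$ uniformly on a small circle around $0$. By the maximum principle, **$\Sigma$ is subcritical at $\zeta=0$ as well.** In particular, each of its Taylor coefficients in $\zeta$ is a subcritical series in $r-1$.

## 5. The model germ: proof of Proposition 4(a)

Put $\tilde A(r)=A(1/r)$. Direct computation gives
$$\tilde A=r^{p-q}A,\qquad p-q\tilde A=r^{-q}(p-qA), \tag{10}$$
$$rA'=\frac{p\,r^q}{r^p-1}(1-\tilde A),\qquad r\tilde A'=\frac{p\,r^{p-q}}{r^p-1}(1-A).$$
Hence $(A-1)\,dA=r^{2q-p}(\tilde A-1)\,d\tilde A$.

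Let $B=(A-1)^2$ in type N, and $B=A^{1/2}+A^{-1/2}-2$ in type I. Both expressions are $\iota$-invariant, so $B(f(r))=B(1/r)$. In both types the identities above give
$$dB(r)=r^{3k}\,d\bigl[B(1/r)\bigr]=r^{3k}\,d\bigl[B(f(r))\bigr]. \tag{11}$$

### 5.1. Convergence of the Fatou coordinate

Since $B$ has a double zero at $1$, (11) gives $f(r)=r-k(r-1)^2+\cdots$. In the coordinate $x=\log r$, reversibility reads $f^{-1}(x)=-f(-x)$. This forces $f(x)=x-kx^2+k^2x^3+\cdots$. So in the coordinate $W=1/(kx)$,
$$f(W)=W+1+O(W^{-2}).$$
The equation $\hat w\circ f=\hat w+1$ then has a unique formal solution $\hat w=W+\sum_{j\ge1}c_jW^{-j}$.

**Lemma 5.** *The series $\hat w-W$ is subcritical.*

*Proof.* The map $F_0(\zeta,r)=(r\zeta,f(r))$ has logarithm $v_1(r)\,\zeta\partial_\zeta+v_2(r)\,\partial_r$, and
$$v_2/v_1=\Sigma(0,r)=-k(r-1)+\cdots.$$
By (11), $F_0$ preserves the form $\zeta^{3k-1}d\zeta\wedge dB$. Its logarithm therefore does too, which means $3kv_1B'+(v_2B')'=0$. Hence
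$$\frac{(v_2B')'}{v_2B'}=-\frac{3k}{\Sigma(0,r)}=\frac3{r-1}+\text{a subcritical series}.$$
Integrating and exponentiating shows that $v_2$ is subcritical. Finally, $d\hat w=dr/v_2$. ∎

**Lemma 6.** *The series $\hat w$ converges.*

*Proof.* For large $R$, the Fatou coordinates $w_\pm(W)=\lim_{n\to\pm\infty}(f^n(W)-n)$ are holomorphic on
$$\{|\operatorname{Im}W|>R\}\cup\{\pm\operatorname{Re}W>R\},$$
and $|f^n(W)-W-n|\le1$ there for $\pm n\ge0$. It suffices to show that $w_+=w_-$ on the two half-planes $|\operatorname{Im}W|>R$. They then glue to a solution meromorphic at infinity, whose expansion is $\hat w$ up to a constant.

Let $|c_j|\le C^jj!^{\,\theta}$ with $0<\theta<1$, and let $w_N$ be the truncation of $\hat w$ at $j=N$. Put $R_N=C'N^\theta$ with $C'$ large. The error $E_N=w_N\circ f-w_N-1$ is bounded on $|W|\ge R_N$, uniformly in $N$. It vanishes at infinity to order at least $N$. So $|E_N|\le C(R_N/|W|)^N$.

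For $|\operatorname{Im}W|\ge3R_N$, telescoping gives
$$w_+(W)-w_-(W)=\sum_{n\in\mathbb Z}E_N(f^n(W))=O(R_N2^{-N}).$$
Far up or far down, $w_+-w_-$ is a holomorphic $1$-periodic function of $w_-$. Its $j$-th Fourier coefficient is therefore $O(R_N2^{-N}e^{8\pi|j|R_N})$. This tends to $0$ as $N\to\infty$, so all the coefficients vanish. ∎

Replacing $r$ by $r^{\gcd(p,q)}$ conjugates $f$ to the model germ of the reduced pair. **For the rest of this section we assume that $p$ and $q$ are coprime**, with $k>0$ computed from the reduced pair.

Inverting $\hat w$ gives a nonconstant function $r(w)$, holomorphic on some region $|w|>R$ including $\infty$, such that
$$r(\infty)=1,\qquad r(w+1)=f(r(w)),\qquad r(-w)=1/r(w).$$
For the last identity, note that by reversibility $-\hat w(1/r)$ solves the same equation as $\hat w(r)$. The two differ by a constant, which a translation of $w$ removes.

### 5.2. Rationality

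This is the key step.

**Lemma 7.** *The function $r(w)$ is rational.*

*Proof.* Let $\mathbb K$ be an algebraic closure of the field of meromorphic germs at $w=\infty$. Extend the shift $w\mapsto w+1$ and the reflection $\varrho:w\mapsto-w$ to automorphisms of $\mathbb K$. Put
$$g(A)=A^q(p-qA)^{p-q},\qquad\text{so that}\qquad \frac{g'}{g}=\frac{pq\,(1-A)}{A\,(p-qA)} .$$
Geometrically, $g$ labels chords of the curve $(\zeta^p,\zeta^q)$ up to scaling. By (10), $g(A)=g(\tilde A)$. Also $r\in\mathbb C(A,\tilde A)$, because (10) gives $r^{p-q}$ and $r^{q}$, and the exponents are coprime.

Define
$$r_n=r(w+n),\qquad a_n=A(r_n),\qquad b_n=\tilde A(r_n),\qquad \lambda_n=g(a_n)=g(b_n).$$
Then $a_{n+1}=\iota b_n$ by (9), and $\varrho\lambda_n=\lambda_{-n}$.

*The roots of $g=\lambda_0$.* The function $g-g(1)$ has a double zero at $1$. Its other zeros are finite and simple. So the equation $g(a)=\lambda_0$ has the two distinct roots $a_0,b_0$, and each of its other roots in $\mathbb K$ is a holomorphic function of $\lambda_0$. Therefore
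$$\varrho\text{ fixes every root of }g(a)=\lambda_0\text{ other than }a_0\text{ and }b_0. \tag{12}$$

*A graph.* Take the vertex set $\mathbb K\setminus\mathbb C$, and join $g(a)$ to $g(\iota a)$ for every $a\in\mathbb K\setminus\mathbb C$. This graph is locally finite, and $\operatorname{Aut}(\mathbb K/\mathbb C)$ acts on it by isometries.

The vertices $\lambda_n$ form a path. They are pairwise distinct, since a nonconstant meromorphic germ at infinity is not periodic. By shift invariance, $\operatorname{dist}(\lambda_i,\lambda_j)=D_{|i-j|}$ for some sequence $D_n$. By local finiteness, $D_n\to\infty$.

*Claim: if $\tau\in\operatorname{Aut}(\mathbb K/\mathbb C)$ fixes $r_n$ for all large $|n|$, then it fixes every $r_n$.*

Suppose not. After conjugating by a shift, we may assume that $\tau$ moves $r_0$ and fixes $r_n$ for all $n<0$. Then it fixes $a_0=\iota b_{-1}$, and hence $\lambda_0$. It moves $b_0$, because $r_0\in\mathbb C(a_0,b_0)$.

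So $\tau b_0$ is a root of $g=\lambda_0$ different from $a_0$ and $b_0$. By (12), $\varrho$ fixes it. Hence $\varrho$ fixes $\lambda'=\tau\lambda_1=g(\iota\tau b_0)$. For large $n$, applying $\tau$, $\varrho$ and $\tau^{-1}$ in turn gives
$$D_{n-1}=\operatorname{dist}(\lambda_1,\lambda_n)=\operatorname{dist}(\lambda',\lambda_n)=\operatorname{dist}(\lambda',\lambda_{-n})=\operatorname{dist}(\lambda_1,\lambda_{-n})=D_{n+1}.$$
This contradicts $D_n\to\infty$ and proves the claim.

*Conclusion.* In an algebraically closed field of characteristic zero, every subfield is the fixed field of the automorphisms that fix it pointwise. So, by the claim, $r_0$ is a rational function of finitely many $r_{n_j}$ with $|n_j|>2R+1$.

That expression is meromorphic outside the discs $|w+n_j|\le R$, and in particular near the disc $|w|\le R$. It equals $r(w)$ on the complement of all these discs, which is connected. Hence $r$ extends meromorphically to the sphere. ∎

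### 5.3. Classification of the rational cases

Put $Q=\frac{d}{dw}B(r(w))$. Then $Q^2$ is rational, and $Q^2\sim\mathrm{const}\cdot w^{-6}$ at infinity. By (11),
$$Q(w)^2=r(w)^{6k}\,Q(w+1)^2 .$$
So at every finite point $w_0$,
$$\operatorname{ord}_{w_0}Q^2=6k\sum_{j\ge0}\operatorname{ord}_{w_0+j}r. \tag{13}$$
The left sides add up to $-6$. Hence **the positive integer $6k$ divides $6$.**

Define $\nu$ by $dB\sim\mathrm{const}\cdot r^{\nu}\,dr/r$ as $r\to0$. By (11), the corresponding exponent as $r\to\infty$ is $3k-\nu$.

Let $w_0$ be a zero or pole of $r$ with largest real part, and let $e\ge1$ be its multiplicity. At a pole, (13) reads $-e(3k-\nu)-1=-3ke$. At a zero, it reads $e\nu-1=3ke$. Thus
$$e\nu=1\qquad\text{or}\qquad e(\nu-3k)=1.$$
We read off $\nu$ from the formula for $A$. The table lists all cases with $k>0$, and the pairs that satisfy both conditions.

| Type | Signs | $\nu$ | $\nu-3k$ | Remaining $(p,q)$ |
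|---|---|---|---|---|
| N | $0<p<q$ | $p$ | negative | $(1,2)$ |
| N | $p<0<q$ | $-p$ | negative | $(-1,1)$ |
| N | $p<q<0$ | $q-p\ge2$ | $-q$ | $(-3,-1),\ (-5,-1)$ |
| I | $0<p<q$ | $p$ | negative | $(1,2),\ (1,5)$ |
| I | $p<0<q$ | $p/2$ | negative | none |

It remains to exclude three pairs. Let $\Pi_d(x)=1+x+\dots+x^{d-1}$. In each case, (9) is a relation between two nonconstant rational functions $a(w)$ and $b(w)$.

* For $(1,5)$ the relation is $\Pi_5(a)\,\Pi_5(b)=25$. The poles of $\Pi_5(b)$ are multiple. So $a$ takes each of the four roots of $\Pi_5$ only with multiplicity greater than $1$.
* For $(-5,-1)$ it is $5/\Pi_5(a)+5/\Pi_5(b)=2$. The same conclusion holds for the four roots of $\Pi_5=5/2$. These are distinct, because the reciprocal polynomial of $2\Pi_5-5$ is Eisenstein at $2$.
* For $(-3,-1)$ it is $3/\Pi_3(a)+3/\Pi_3(b)=2$. All zeros and poles of $\Pi_3(b)-\frac34=(b+\frac12)^2$ are multiple. So the same conclusion holds for the four distinct roots of $\Pi_3=\pm\frac32$.

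In each case $a$ has total ramification at least $4\cdot\frac12\deg a$. The Riemann–Hurwitz formula says it equals $2\deg a-2$. This contradiction proves Proposition 4(a). ∎

## 6. Fractional exponents: proof of Proposition 4(b)

We return to the original pair $(p,q)$. By (a), since $p<q$, it is a positive multiple of $(1,2)$, or in type N of $(-1,1)$.

Choose $\zeta$ so that $u=\zeta^p$, and put $\xi=\zeta^{|p|}$. Let $Y=v$ if $p>0$, and $Y=v/u$ if $p<0$. Then $(\xi,Y)$ is an affine chart of $\mathbb{CP}^2$, and $Y=c\,(\xi^2+\cdots)$ is a Puiseux series with $c\neq0$. We must show that only integer exponents occur.

Suppose instead that the first non-integer term is $c\,\epsilon\,\psi(\xi)$, where
$$\psi(\xi)=\xi^{2+\mu},\qquad \mu>0,\quad\mu\notin\mathbb Z,\quad \epsilon\ne0.$$

### A linear equation

Let $\xi_0,\xi_1$ be the values of $\xi$ at the ends of a chord. Define new coordinates $(t,z)$ by
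$$(\xi_0,\xi_1)=(t,\ t+z)\quad\text{(N)},\qquad (\xi_0,\xi_1)=\bigl(t(t-z),\ t(t+z)\bigr)\quad\text{(I)}.$$
Put $l=1$ in type N and $l=2$ in type I. The ratio $z/t$ is a local coordinate on the $r$-line at $1$.

A *term of weight $j$* is $t^{lj}$ times a power series in $z/t$. Expansion in powers of $\zeta$ is then expansion by weights $j\in|p|^{-1}\mathbb Z_{\ge0}$. In particular, by Section 4, the slope $S=dz/dt$ of the formal foliation is a sum of subcritical terms.

The weight-zero part of $F$ is $(t,z)\mapsto(t+z,z)$, as one checks from (9). So $S$ has no term of weight zero. Write
$$F=(t+z+a,\ z+b),$$
where $a/t$ and $b/t$ contain only positive weights. By (8), they contain no non-integer weight below $\mu$. The same is true of $S$, which is computed from $\log F^*$.

Invariance of the formal foliation reads
$$(S\circ F)\,(1+S+a_t+a_zS)=S+b_t+b_zS .$$
A product of two or more of the positive-weight terms present cannot have weight $\mu$. Let $S^{[\mu]}$ and $b^{[\mu]}/t$ be the parts of weight $\mu$. We obtain
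$$S^{[\mu]}(t+z,z)-S^{[\mu]}(t,z)=\partial_tb^{[\mu]}. \tag{14}$$

### The right side

For the same reason, $b^{[\mu]}$ is the first-order variation produced by the curve $Y=\xi^2+\epsilon\psi(\xi)$. In type N we may use the limiting law $\mathcal A_++\mathcal A_-=2$, since the corrections in (8) carry a factor $m^2$ and do not contribute to weight $\mu$.

Write $\equiv$ for equality modulo differences $\phi(t+z,z)-\phi(t,z)$ of convergent terms.

*Type N.* The limiting law says that the slopes of the two chords average to the slope of the tangent. For $p<0$ we have $\Delta v/\Delta u=Y-\xi\,\Delta Y/\Delta\xi$, so the law has the same form in the chart $(\xi,Y)$. It gives
$$b^{[\mu]}=\epsilon\Bigl(2\psi'(t+z)-\frac{\psi(t+2z)-\psi(t)}z\Bigr)\equiv2\epsilon\,\psi'(t).$$

*Type I.* Put $t_1=t+z$. The unperturbed next point is $\xi_2=t_1(t_1+z)$. Write $\psi_j=\psi(\xi_j)$. The unperturbed chord slopes are $2t^2$ and $2t_1^2$, and the tangent slope is $2\xi_1$. Logarithmic differentiation of the law in $\epsilon$ gives
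$$\frac{\dot\xi_2}{2t_1^2}=\frac{\psi'(\xi_1)}{\xi_1}-\frac{\psi_1-\psi_0}{4t^3z}-\frac{\psi_2-\psi_1}{4t_1^3z}.$$
The new value of $z$ is $(\xi_2-\xi_1)/\sqrt{2(\xi_1+\xi_2)}$. Hence
$$b^{[\mu]}=\epsilon\,\frac{t+t_1}2\cdot\frac{\dot\xi_2}{2t_1^2}.$$
Shift the term containing $\psi_0$ forward by one step, and the term containing $\psi_2$ backward by one step. Since $\xi_1=tt_1$, this gives
$$b^{[\mu]}\equiv\epsilon\,\frac{t+t_1}2\Bigl(\frac{\psi'(\xi_1)}{\xi_1}-\frac{\psi_1}{\xi_1^2}\Bigr)=\frac\epsilon2\,\partial_t\bigl(\xi_1^{1+\mu}\bigr).$$

Set $z=1$ and $t=w$ in (14), and absorb the convergent differences into $S^{[\mu]}$. We obtain a series $\mathcal T(w)$, equal to a power of $w$ times a subcritical series in $1/w$, such that
$$\mathcal T(w+1)-\mathcal T(w)=G''(w). \tag{15}$$
Here $G=w^{2+\mu}$ in type N, and $G=(w(w+1))^{1+\mu}$ in type I.

### The contradiction

Apply the formal Borel transform $\mathcal B\,w^{-\alpha}=x^{\alpha-1}/\Gamma(\alpha)$. For all exponents, it turns $\partial_w$ into multiplication by $-x$. So (15) becomes
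$$(e^{-x}-1)\,\mathcal B\mathcal T=x^2\,\mathcal BG .$$
By subcriticality, $\mathcal B\mathcal T$ is a power of $x$ times an entire function. Thus $\mathcal BG$ vanishes at $2\pi i$ and at $4\pi i$.

In type N, $\mathcal BG=x^{-3-\mu}/\Gamma(-2-\mu)$. This does not vanish, because $\mu\notin\mathbb Z$.

In type I, write $w(w+1)=(w+\frac12)^2-\frac14$. The binomial series and the duplication formula for $\Gamma$ give
$$\mathcal BG=\frac{\sqrt\pi}{\Gamma(-1-\mu)}\,e^{-x/2}\,x^{\alpha}\,I_\alpha(x/2),\qquad \alpha=-\mu-\tfrac32,$$
where $I_\alpha$ is the modified Bessel function. The constant is nonzero, so $J_\alpha(\pi)=J_\alpha(2\pi)=0$. But $\sqrt x\,J_\alpha(x)$ is a nonzero solution of
$$\phi''+\Bigl(1-\frac{\alpha^2-1/4}{x^2}\Bigr)\phi=0,$$
and $\alpha^2>\frac14$. By Sturm's comparison theorem, its positive zeros are more than $\pi$ apart. This contradiction proves Proposition 4(b). ∎

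## 7. Proofs of the rigidity statements

**Proof of Theorem C.** At a point mapped into $\mathbb C^2$ we have $0<p<q$, so $k_P>0$. Apply Lemma 2 and Proposition 4(b). ∎

**Proof of Theorem B.** Let $X:\mathcal C\to\mathbb{CP}^2$ be the normalization of the irreducible curve containing $\gamma$. Let $d\ge2$ be its degree and $\mathsf g$ its genus. By Lemma 2, $X$ is subcritical, and this is all that we use.

Let $k_P>0$. By Section 6, the germ of $X$ at $P$ factors through $\zeta^{|p|}$. Since $X$ is generically injective, $|p|=1$. Thus $k_P=1$ in type N and $k_P=\frac12$ in type I.

The divisor of $\Theta$ has degree $6(2\mathsf g-2)$, so
$$\sum_P(1-k_P)=2-2\mathsf g .$$
Every term is nonnegative. Call $P$ an *end* if $k_P\le0$. Each end contributes at least $1$, so there are at most two.

*Two ends.* Then $\mathsf g=0$ and both ends have $k_P=0$. All other points have $k_P=1$, so they are of type N. Choose a global coordinate $\zeta$ with the ends at $0$ and $\infty$. Then $\Theta=\mathrm{const}\cdot(d\zeta/\zeta)^6$.

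The rational function
$$e^{2i\vartheta}=\frac{d(x_1+ix_2)}{d(x_1-ix_2)},$$
where $\vartheta$ is the tangent angle, has zeros and poles only at points of type I. So it is a monomial, and $\kappa\,d\ell=d\vartheta=\mathrm{const}\cdot d\zeta/\zeta$. Hence $\kappa^2=d\vartheta^6/\Theta$ is constant, and $\gamma$ lies on a circle.

*At most one end.* Let $0<a_1(P)<a_2(P)\le d$ be the nonzero orders of vanishing of linear forms at $P$. Plücker's formula [GH, Ch. 2, §4] states that
$$\sum_P\bigl(a_1(P)+a_2(P)-3\bigr)=3d+6\mathsf g-6 .$$
At every point that is not an end, $(a_1,a_2)=(1,2)$ by Proposition 4(b). The end, if there is one, contributes at most $2d-4$. Hence $d+6\mathsf g\le2$, and so $d=2$. ∎

**Proof of Corollary D.** (i) Let $H$ be the integral. Move to a generic nearby tangent line and, if necessary, replace $H$ by $1/H$. Then $H$ is holomorphic in $(\varphi,\eta)$. By (2), $H_\eta\not\equiv0$ and $\hat S=-H_\varphi/H_\eta$. So $\hat S$ converges near a generic point. By Lemma 1 the normalization is subcritical, and the preceding proof applies.

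(ii) Use the adapted coordinates given by the abscissa and its increment. Each coefficient $S_j$ then depends continuously on $f$. Fix a segment $E\subset(-\frac12,\frac12)$ with rational endpoints, a rational $\theta\in(0,1)$ and a positive integer $C$. The set of admissible $f$ with
$$\|S_j\|_E\le C^{j+1}j!^{\,\theta}\quad\text{for all }j$$
is relatively closed. By Lemma 1 and the proof of Theorem B, it contains no polynomial of degree at least $3$. Such polynomials are dense, so the set is nowhere dense. By Lemma 2, these countably many sets contain every exceptional $f$. ∎
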